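# The differential relations among mock and false theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mock theta functions with linearly independent shadows are algebraically independent, together with all their derivatives, over the field of modular forms. Thus every algebraic or differential identity among mock theta functions follows from linear ones. The same theorem covers false theta functions and odd-weight Eisenstein series. It solves Zudilin's problem on $q$-zeta values and proves a freeness conjecture of Bringmann, Pandey and van Ittersum. We also prove a modular transformation law for theta series over nondegenerate simplicial cones of any rank and signature, and for false Appell–Lerch series. Such a series satisfies an algebraic differential equation only if it is a combination of quasimodular forms.

## 1. Introduction

Chen and Wang [CW] prove many identities for mock theta functions and raise two structural questions. Do mock theta functions with similar representations have "further deep relations"? What are the modular properties of the series

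$$\overline m(x,q,z)=\sum_{n\in\mathbb Z}\frac{\operatorname{sg}(n)(-1)^nq^{\binom n2}z^n}{1-q^{n-1}xz},\qquad \overline f_{a,b,c}(x,y,q)=\sum_{\operatorname{sg}(r)=\operatorname{sg}(s)}(-x)^r(-y)^sq^{a\binom r2+brs+c\binom s2}\ ?$$

Here $\operatorname{sg}(n)=1$ for $n\ge0$ and $-1$ otherwise. These series are the "false" versions of the building blocks $m$ and $f_{a,b,c}$ of [HM]. We answer both questions.

### Previous results

- Modular forms satisfy algebraic differential equations. Mahler [Ma] showed that $\tau,q,E_2,E_4,E_6$ are algebraically independent.
- Linear relations among mock theta functions, modulo modular forms, are governed by their shadows (Zwegers [Zw1]). Griffin, Ono and Rolen [GOR] proved that no modular form cancels all the singularities of a mock theta function. To my knowledge, no mock theta function was known to be differentially transcendental.
- Zudilin [Zu, Problem 2] asked for the algebraic independence of the $q$-zeta values. Pupyrev [P] proved linear independence and partial algebraic results.
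- Transformation laws for false-indefinite series of signature $(1,1)$ are known when they come from Maass forms [Zw2, BCN]. Murakami [Mu] treats positive definite forms of any rank, and a class of series of signature $(r-1,1)$. In arbitrary signature, special signed combinations of cones have modular completions [ABMP, N].

### Conventions

Put $e(x)=e^{2\pi ix}$, $q=e(\tau)$ and $D=q\,d/dq$. Let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. They generate the monoid of matrices in $SL_2(\mathbb Z)$ with nonnegative entries.

Let $\Gamma\subset\Gamma(24)$ have finite index; we shrink it whenever necessary. Let $\Gamma^+$ be the set of its elements with nonnegative entries. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ and $k\in\frac12\mathbb Z$, put

$$J_\gamma(\tau)=\eta(\gamma\tau)/\eta(\tau)=\pm\sqrt{c\tau+d},\qquad f|_k\gamma=J_\gamma^{-2k}\,(f\circ\gamma).$$

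Let $M_k$ be the space of weakly holomorphic modular forms for this action. *Quasimodular forms* are polynomials in $E_2$ with such forms as coefficients.

Let $\mathcal R$ be the field of germs of meromorphic functions on complex neighbourhoods $U$ of $(0,\infty)$. It contains $\tau$ and $\mathbb F=\bigcup_N\mathbb C(q^{1/N})$. We combine these germs with functions on the upper half-plane $\mathbb H$ by restricting both to $U\cap\mathbb H$.

**Let $K$ be the differential field generated by $\mathcal R$, $E_2$ and all the $M_k$.** Shrinking $\Gamma$ replaces $K$ by an algebraic extension, which affects none of our statements. Functions are *differentially independent* if they and all their derivatives are algebraically independent.

Let $k=1$ or $k\in\{\frac32,\frac12,-\frac12,\dots\}$. Let $g=\sum a(n)q^n$ be a holomorphic modular form of weight $2-k$, cuspidal unless $k=\frac32$. Put

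$$g^*(\tau)=\overline{\int_\tau^{i\infty}g(z)(z-\bar\tau)^{-k}dz},\qquad \tilde g(\tau)=\sum_{n>0}a(n)n^{k-1}q^n\quad(k\ne1).$$

A holomorphic function $f$ on $\mathbb H$ is *mock modular of weight $k$ with shadow $g$* if $f+g^*$ is invariant in weight $k$ and has at most linear exponential growth at the cusps. If $g$ is a unary theta series, then $f$ is a mock theta function and $\tilde g$ is a false theta function. The weights $k\in\mathbb Z_{\le0}$ must be excluded, since there $D^{1-k}f$ is modular.

Finally, let $G_k=\sum_{n\ge1}\sigma_{k-1}(n)q^n$. This is the $q$-zeta value $\zeta_q(k)$.

### New results

**Theorem A.** *Take finitely many functions of the following three kinds:*

1. *mock modular forms, those of each weight having linearly independent shadows;*
2. *series $\tilde g$, where the forms $g$ of each weight are linearly independent;*
3. *distinct series $G_k$ with $k\ge1$ odd.*

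*Taken together, these functions are differentially independent over $K$.*

A linear relation among shadows says that the corresponding combination of mock modular forms is modular. By Theorem A, these relations generate all algebraic differential relations.

**Corollary 1.** *The 44 classical mock theta functions listed in [CW] fall into the 28 classes of Section 4. Two functions in one class satisfy a known relation $H_1-cq^tH_2\in K$. Representatives of the 28 classes are differentially independent over $K$.*

In particular, none of them satisfies an algebraic differential equation. The functions in any one row of [CW, Table 1] lie in different classes, so they satisfy no algebraic differential relation.

**Corollary 2.**

1. *The series $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ and $\zeta_q(1),\zeta_q(3),\zeta_q(5),\dots$ are algebraically independent over $\mathbb C(q)$. This solves [Zu, Problem 2].*
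2. *The Eisenstein-type series $f_2,f_4,\dots$ attached to partition ranks in [BPI], together with $E_2,E_4,E_6$, are algebraically independent, as conjectured there.*
3. *The Hurwitz class number series, Rogers' series $\sum_{n\ge0}(-1)^nq^{n(n+1)/2}$ and MacMahon's product $\prod(1-q^n)^{-n}$ satisfy no algebraic differential equation.*

For the second question, let $A$ be a symmetric rational $r\times r$ matrix, and put $Q(x)=\frac12x^TAx$ and $\langle x,y\rangle=x^TAy$. Call $A$ *admissible* in either of two cases:

- all principal minors of $A$ are nonzero, and $Q>0$ on $\mathbb R_{\ge0}^r\setminus\{0\}$;
- $A$ is the *Appell matrix* $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$.

Let $\Lambda=N\mathbb Z^r$ be an even lattice for $Q$, with dual $\Lambda^*$. The *cone series* are

$$\Theta_\mu(\tau)=\sum_{x\in\mu+\Lambda,\ x>0}q^{Q(x)}\qquad(\mu\in\Lambda^*/\Lambda),$$

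where inequalities between vectors are coordinatewise. A *face series* is a cone series of a proper admissible principal submatrix. The empty matrix gives the series $1$.

**Theorem B.** *Let $\omega$ be the Weil representation of $\Lambda$. There are finitely many face series $\theta_j$ such that, for every $\gamma\in SL_2(\mathbb Z)$ with nonnegative entries,*

$$(c\tau+d)^{-r/2}\Theta_\mu(\gamma\tau)-\sum_\nu\omega_{\mu\nu}(\gamma)\Theta_\nu(\tau)\in\sum_j\mathcal R\,\theta_j(\tau).$$

So cone series are quantum modular of higher depth: the error terms are series of lower rank, with coefficients that continue across the real axis.

**Theorem C.** *Let $F$ be a polynomial over $\mathbb F$ in modular forms and rescaled cone series $\Theta_\mu(t\tau)$, $t\in\mathbb Q_{>0}$. The following are equivalent:*

1. *$F$ satisfies an algebraic differential equation over $\mathbb C$;*
2. *$F$ satisfies one over $K$;*
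3. *$F$ is an $\mathbb F$-linear combination of quasimodular forms.*

Theorems B and C cover $m$ and $\overline m$, as well as $f_{a,b,c}$ and $\overline f_{a,b,c}$ with $a,c>0$, $b\ge0$ and $b^2\ne ac$. The arguments may be any roots of unity times rational powers of $q$ at which the series are defined.

The minimal-relation argument in Section 2 is in the tradition of Hölder, Ostrowski and Kolchin; compare [HS]. Continuing the error of modularity across the real line is the idea behind Zagier's holomorphic quantum modular forms. The degree argument in Section 5 is borrowed from linear complementarity theory [CPS].

## 2. An independence criterion

Let $\mathcal G$ be the ring of germs of meromorphic functions on sets $U\cap\mathbb H$ that are holomorphic and $O(e^{C/\operatorname{Im}\tau})$ near each point of $(0,\infty)$ outside a closed discrete set. It is a differential domain containing $\mathcal R$ and all the series above. The monoid $\Gamma^+$ acts on $\mathcal G$ and on $\mathcal R$ by composition.

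**Lemma 2.1.**

(a) *If $f\in\mathcal G$ and $f|_k\gamma=f$ for all $\gamma\in\Gamma^+$, then $f\in M_k$.*

(b) *Suppose $\rho\in\mathcal R$ and $\rho+tE_2\in M_k$, where $t\in\mathbb C$ is zero unless $k=2$. Then $t=0$, and $\rho$ is a constant, which vanishes unless $k=0$.*

(c) *A $\Gamma^+$-stable subspace of $\mathcal R^n$ has a basis in $\mathbb C^n$.*

*Proof.* (a) Choose $\gamma\in\Gamma^+$ with positive entries and a small disc $\Delta$ about its attracting fixed point, which is positive. The sets $\gamma^{-n}\Delta\cap\mathbb H$ exhaust $\mathbb H$, so $f=f|_k\gamma^n$ extends meromorphically to $\mathbb H$.

Next, $\Gamma^+$ generates $\Gamma$. Indeed, choose $N$ with $T^N,L^N\in\Gamma$. If $c>0$, then $T^{nN}\gamma T^{nN}\in\Gamma^+$ for large $n$. The other cases reduce to this one by inverting or multiplying by $L^N$.

So $f$ is $\Gamma$-invariant. Every half-disc centred on the real axis contains a translate of each point of $\mathbb H$, and its diameter contains a translate of each cusp. The definition of $\mathcal G$ now gives $f\in M_k$.

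(b) Put $f=\rho+tE_2$. The function

$$(\tau+1)^{-k}\rho(L\tau)+\frac{6t}{\pi i(\tau+1)}=(\tau+1)^{-k}f(L\tau)-tE_2(\tau)$$

is periodic. Since $L\infty=1$, for large $|\tau|$ it is a convergent Laurent series in $\tau^{-1/2}$ with finite principal part. Hence it is a constant $C$. Thus

$$\rho(w)=C(1-w)^{-k}-\frac{6t}{\pi i}(1-w)^{-1}.$$

But $\rho=f-tE_2$ is periodic, and the claim follows.

(c) By uniqueness, the reduced echelon basis is fixed by $\Gamma^+$. Its entries are constant by (a) and (b). ∎

Put $Z=E_2/12$ and $\vartheta_k=D-kZ$. We use the standard formulas

$$Z|_2\gamma=Z+u_\gamma,\quad u_\gamma=\frac c{2\pi i(c\tau+d)},\quad DZ=Z^2-\frac{E_4}{144},\quad(\vartheta_kf)|_{k+2}\gamma=\vartheta_k(f|_k\gamma).$$

Let $\mathbf M=\bigoplus_kM_k$ be the external direct sum, a graded domain. Let $\mathcal Z_s$ be the $\mathcal R$-span of the functions $aZ^j$ with $a$ modular and $0\le j<s$.

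Consider families $r_\nu=(r_{\nu,\gamma})_{\gamma\in\Gamma^+}$ of elements of $\mathcal R$, each with a weight $\kappa_\nu\in\frac12\mathbb Z$. Call them *independent* if, for each $\kappa$, an identity

$$\sum_{\kappa_\nu=\kappa}c_\nu r_{\nu,\gamma}=\rho|_\kappa\gamma-\rho\qquad\text{for all }\gamma\in\Gamma^+,$$

with $c_\nu\in\mathbb C$ and $\rho\in\mathcal R$, forces all $c_\nu=0$. We always take $r_0=u$ and $\kappa_0=2$. By Lemma 2.1, $r_0$ alone is independent.

**Proposition 2.2.** *Let $r_0,\dots,r_t$ be independent, with all $\kappa_\nu\notin\mathbb Z_{\le0}$. Let $s\ge0$ be an integer. Suppose $f_1,\dots,f_n\in\mathcal G$ satisfy*

$$f_i|_{k_i}\gamma-f_i\in\sum_{\nu=1}^tr_{\nu,\gamma}b_{i\nu}Z^s+\mathcal Z_s\qquad(\gamma\in\Gamma^+),$$

*where $b_{i\nu}\in M_{k_i-\kappa_\nu-2s}$ and the matrix $(b_{i\nu})$ has rank $n$ over $\mathbf M$. Then the $f_i$ are differentially independent over $K$.*

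*Proof.* Let $y_{ij}$ be the $j$-th iterated $\vartheta$-derivative of $f_i$, of weight $k_i+2j$. If $\rho\in\mathcal R$ and $b\in M_w$, then

$$\vartheta_k(\rho bZ^l)\equiv(w+l-k)\rho bZ^{l+1}\pmod{\mathcal Z_{l+1}}.$$

By induction on $j$,

$$y_{ij}|_{k_i+2j}\gamma-y_{ij}\in\sum_{\nu\ge1}\lambda_{\nu j}\,r_{\nu,\gamma}b_{i\nu}Z^{s+j}+\mathcal Z_{s+j},\tag{1}$$

where $\lambda_{\nu j}=(-1)^j\prod_{l=0}^{j-1}(\kappa_\nu+s+l)\ne0$.

Let $P=\mathcal R\otimes_{\mathbb C}\mathbf M[X,Y_{ij}]$. Map $P$ to $\mathcal G$ by $X\mapsto Z$ and $Y_{ij}\mapsto y_{ij}$. It suffices to show that the kernel $I$ is zero.

We use two gradings. The *weight* extends that of $\mathbf M$, with $X$ of weight $2$ and $Y_{ij}$ of weight $k_i+2j$. The *degree* is $0$ on $\mathcal R\otimes\mathbf M$, with $\deg X=1$ and $\deg Y_{ij}=s+j+1$.

By (1), composition with $\gamma$ lifts to a ring endomorphism $\sigma_\gamma$ of $P$, which preserves $I$. If $v\in\mathbf M[X,Y_{ij}]$ is homogeneous of weight $w(v)$ and degree $d$, then

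$$J_\gamma^{-2w(v)}\sigma_\gamma v=v+\sum_{\nu=0}^tr_{\nu,\gamma}\,\delta_\nu v+(\text{terms of degree}\le d-2),\tag{2}$$

where

$$\delta_0=\frac\partial{\partial X},\qquad\delta_\nu=\sum_{i,j}\lambda_{\nu j}b_{i\nu}X^{s+j}\frac\partial{\partial Y_{ij}}\quad(\nu\ge1).$$

Each $\delta_\nu$ lowers the degree by $1$ and the weight by $\kappa_\nu$.

Fix a bihomogeneous $\mathbb C$-basis $\{v\}$ of $\mathbf M[X,Y_{ij}]$, and suppose $I\ne0$. Choose a nonzero $p=\sum\rho_vv\in I$ of least degree $d$ and, subject to this, with fewest terms of degree $d$. Normalize one of these terms to have coefficient $1$, and let $w$ be its weight. Then $J_\gamma^{-2w}\sigma_\gamma p-p$ lies in $I$ and has fewer terms of degree $d$. So it is zero.

In degree $d$, this says that $\rho_v|_{w-w(v)}\gamma=\rho_v$. By Lemma 2.1, the degree $d$ part $p_d$ has constant coefficients and is homogeneous of weight $w$.

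Now let $v$ have degree $d-1$, and put $\kappa=w-w(v)$. Let $c_\nu\in\mathbb C$ be the coefficient of $v$ in $\delta_\nu p_d$; it vanishes unless $\kappa_\nu=\kappa$. By (2),

$$\rho_v|_\kappa\gamma-\rho_v+\sum_\nu c_\nu r_{\nu,\gamma}=0\qquad(\gamma\in\Gamma^+).$$

Independence gives $c_\nu=0$. Hence $\delta_\nu p_d=0$ for all $\nu$.

The case $\nu=0$ shows that $p_d$ does not involve $X$. For $\nu\ge1$, the coefficient of $X^{s+j}$ in $\delta_\nu p_d$ then gives $\sum_ib_{i\nu}\,\partial p_d/\partial Y_{ij}=0$. By the rank condition, $p_d$ involves no $Y_{ij}$.

So $d=0$, and $p$ is a nonzero element of $M_w$. Such an element does not lie in $I$, a contradiction. ∎

**Corollary 2.3.** *Let $f_i\in\mathcal G$ and $k_i\notin\mathbb Z_{\le0}$, with $f_i|_{k_i}\gamma-f_i\in\mathcal R$ for all $\gamma\in\Gamma^+$. Suppose that the $f_i$ of each weight $k$ are $\mathbb C$-linearly independent modulo $\mathcal R+M_k$, or modulo $\mathcal R+M_2+\mathbb CE_2$ if $k=2$. Then the $f_i$ are differentially independent over $K$.*

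*Proof.* By Lemma 2.1, $u$ and the families $f_i|_{k_i}\gamma-f_i$ are independent. Apply Proposition 2.2 with $s=0$ and the identity matrix. ∎

## 3. Proof of Theorem A

In this section "continues" means "continues meromorphically".

### Transformation laws

These laws are known [Zw1, LZ, BC]. We derive them because their signs matter.

Let $\gamma\in\Gamma$ have $c>0$, and let $\ell$ be the vertical ray from $-d/c$ to $i\infty$. Put

$$p_\gamma(\tau)=\int_\ell g(z)(z-\tau)^{-k}dz,\qquad-\tfrac\pi2<\arg(z-\tau)<\tfrac{3\pi}2.$$

This function is holomorphic on $\mathbb C\setminus\ell$. If $f$ is mock modular with shadow $g$, substituting $z\mapsto\gamma z$ in $g^*(\gamma\tau)$ gives

$$f|_k\gamma-f=\overline{p_\gamma(\bar\tau)}.\tag{3}$$

For $k\ne1$, put $C_k=\Gamma(1-k)(i/2\pi)^{1-k}$. Termwise integration gives

$$C_k\tilde g(\tau)=\int_\tau^{i\infty}g(z)(z-\tau)^{-k}dz.$$

When $k=\frac32$, an integral starting at $\tau$ means the unique primitive of the form $(z-\tau)^{-1/2}$ times a holomorphic function. This convention is compatible with changes of variable.

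The same substitution gives $C_k\tilde g|_k\gamma=\int_\tau^{-d/c}g(z)(z-\tau)^{-k}dz$, along the geodesic, with the branch

$$\arg(z-\tau)=\tfrac\pi2+\arg(cz+d)+\arg(c\tau+d).$$

As $z\to-d/c$, this tends to $\pi+\arg(c\tau+d)$. So it is the branch used in $p_\gamma$ when $\tau$ is to the right of $\ell$, and it is larger by $2\pi$ when $\tau$ is to the left. Cauchy's theorem gives, on $\mathbb H$,

$$p_\gamma=\begin{cases}C_k(\tilde g-\tilde g|_k\gamma)&\text{to the right of }\ell,\\ C_k(\tilde g+\tilde g|_k\gamma)&\text{to the left of }\ell.\end{cases}\tag{4}$$

For $k=1$, $p_\gamma$ is a Cauchy integral, and it jumps by $\pm2\pi ig$ across $\ell$.

Now let $k\ge1$ be odd. For $\tau$ in the first quadrant and small $s>0$, summing the residues at $x=n$ and $x=n/\tau$, $n\ge1$, gives

$$G_k(\tau)-\tau^{-k}G_k(-1/\tau)=\int_{s-i\infty}^{s+i\infty}\frac{x^{k-1}e(\tau x)\,dx}{(1-e(x))(1-e(\tau x))}.$$

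The right side is holomorphic for $\operatorname{Re}\tau>0$. We have $L\tau=1-1/(\tau+1)$. Therefore $G_k|_k\gamma-G_k\in\mathcal R$ for every $\gamma\in SL_2(\mathbb Z)$ with nonnegative entries, with the usual slash operator of integral weight.

Replacing $\gamma$ by $T^n\gamma T^n$ shows that $G_k|_k\gamma-G_k$ continues across a right half-line whenever $c>0$. Apply this to $\left(\begin{smallmatrix}-a&b\\c&-d\end{smallmatrix}\right)$ and use $\overline{G_k(-\bar\tau)}=G_k(\tau)$. Since $k$ is odd,

$$G_k|_k\gamma+G_k\ \text{ continues across a left half-line whenever }c>0.\tag{5}$$

Thus all the functions in Theorem A satisfy the first hypothesis of Corollary 2.3.

### Natural boundaries

**Lemma 3.1.** *If $g\ne0$, none of $g$, $\tilde g$ and $G_k$ continues across any real point.*

*Proof.* A function that continues across a point is holomorphic across some interval.

For $g$, the invariant function $(\operatorname{Im}\tau)^{1-k/2}|g(\tau)|$ would tend to $0$ on that interval. Every orbit accumulates there, so $g=0$.

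The claim for $\tilde g$ follows from the claim for $g$, because

$$g(\tau)-a(0)=\sqrt2\,D^{3/2-k}\int_0^\infty\tilde g(\tau+it)\,t^{-1/2}dt.$$

Finally, write $G_k=\sum_{n\ge1}\operatorname{Li}_{1-k}(q^n)$ and put $q=\zeta e^{-t}$, where $\zeta$ has order $N$. As $t\to0^+$, the terms with $N\mid n$ contribute $\gg t^{-1}\log(1/t)$ and the others contribute $O(1/t)$. So $G_k$ is unbounded near every root of unity. ∎

### Linear independence

The weight $2$ does not occur in Theorem A. So suppose

$$f+\phi\in\rho+M_k,\qquad\rho\in\mathcal R,$$

where $f$ is zero or mock modular with shadow $g$, and $\phi$ is some $\tilde h$ or a multiple of $G_k$. By Corollary 2.3, it remains to show that $\phi=0$ and $g=0$.

The germ $\rho$ extends to a periodic function on $\mathbb H$. It therefore continues to a half-plane $\operatorname{Im}\tau>-\varepsilon$. Choose $\gamma\in\Gamma$ with $c>1/\varepsilon$. By (3),

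$$\phi|_k\gamma-\phi=(\rho|_k\gamma-\rho)-(f|_k\gamma-f)$$

continues across $\mathbb R\setminus\{-d/c\}$. By (4) or (5), $\phi|_k\gamma+\phi$ continues across a left half-line. Hence $\phi$ continues across a real point, and $\phi=0$ by Lemma 3.1. If $\phi=\tilde h$, the lemma also gives $h=0$.

Now $\overline{p_\gamma(\bar\tau)}=\rho|_k\gamma-\rho$. On the circle $|c\tau+d|=1$ we have $|\operatorname{Im}\gamma\tau|=|\operatorname{Im}\tau|<\varepsilon$. So $\rho|_k\gamma-\rho$, and hence $p_\gamma$, continues indefinitely along this circle in both directions.

Continue $p_\gamma$ from the bottom of the circle to its upper left arc, once in each direction. Both resulting branches continue across the leftmost point of the circle. If $k\ne1$, their sum is $2C_k\tilde g$ by (4). If $k=1$, their difference is $\pm2\pi ig$. Lemma 3.1 gives $g=0$. This proves Theorem A. ∎

## 4. Proofs of the corollaries

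**Corollary 1.** Write $m(x,q)$ for $m(x,q,z)$, since changing $z$ adds only a theta quotient. Write $g_3$ for the universal mock theta function called $g$ in [HM]. Modulo theta quotients,

$$g_3(x,q)\equiv-x^{-1}m(q^2x^{-3},q^3)-x^{-2}m(qx^{-3},q^3).$$

By [HM, Section 5], each function in the following table is a nonzero monomial times the indicated block, plus an element of $K$. The 28 classes are the 28 blocks.

| Order | Functions | Block | $\lambda$ |
|---|---|---|---|
| 2 | $A$ | $m(q,q^4)$ | 1/8 |
| 2 | $B$ | $m(1,q^4)$ | 1/2 |
| 2, 8 | $\mu,U_0,U_1$ | $m(-q,q^4)$ | 1/8 |
| 3 | $f,\chi$ | $m(-q,q^3)$ | 1/24 |
| 3 | $\phi,\psi$ | $m(q,-q^3)$ | 1/24 |
| 3 | $\omega,\rho$ | $m(q,q^6)$ | 1/3 |
| 3 | $\nu$ | $m(q^2,q^{12})$ | 2/3 |
| 5 | $F_0,\chi_0$ | $g_3(q,q^5)$ | 1/120 |
| 5 | $\phi_0$ | $g_3(-q,-q^5)$ | 1/120 |
| 5 | $F_1,\chi_1$ | $g_3(q^2,q^5)$ | 49/120 |
| 5 | $\phi_1$ | $g_3(q^2,-q^5)$ | 49/120 |
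| 5 | $f_0,\psi_0$ | $g_3(q^2,q^{10})$ | 1/60 |
| 5 | $f_1,\psi_1$ | $g_3(q^4,q^{10})$ | 49/60 |
| 6 | $\phi,\gamma,\phi_-$ | $m(q,q^3)$ | 1/24 |
| 6 | $\psi,\psi_-$ | $m(1,q^3)$ | 3/8 |
| 6 | $\rho,\lambda$ | $m(1,q^6)$ | 3/4 |
| 6 | $\sigma,\mu$ | $m(q^2,q^6)$ | 1/12 |
| 7 | $\mathcal F_0$ | $g_3(q,q^7)$ | 1/168 |
| 7 | $\mathcal F_1$ | $g_3(q^2,q^7)$ | 25/168 |
| 7 | $\mathcal F_2$ | $g_3(q^3,q^7)$ | 121/168 |
| 8 | $S_0,T_0$ | $m(-q^3,q^8)$ | 1/16 |
| 8 | $S_1,T_1$ | $m(-q,q^8)$ | 9/16 |
| 8 | $V_0$ | $m(1,q^8)$ | 1 |
| 8 | $V_1$ | $m(q^2,q^8)$ | 1/4 |
| 10 | $\phi$ | $m(q,q^{10})$ | 4/5 |
| 10 | $\psi$ | $m(q^3,q^{10})$ | 1/5 |
| 10 | $X$ | $m(-q^2,q^5)$ | 1/40 |
| 10 | $\chi$ | $m(-q,q^5)$ | 9/40 |

Let $\epsilon=\pm1$. By [Zw1, Chapter 1], up to a finite sum of monomials, the function $q^{-(M-2a)^2/8M}m(\epsilon q^a,q^M)$ is mock modular of weight $\frac12$. Its shadow is a nonzero multiple of

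$$\sum_{j\in\mathbb Z}(-\epsilon)^jn_j\,q^{n_j^2/8M},\qquad n_j=2Mj+M-2a.$$

The blocks with negative base are obtained by $\tau\mapsto\tau+\frac12$. So each normalized block has a nonzero shadow, with leading exponent $\lambda$ and all exponents in $\lambda+\mathbb Z$.

Different values of $\lambda$ in the table are distinct modulo $1$. The repeated values also give independent shadows:

- For $\lambda=1/8$, the shadows are multiples of $\sum_{n>0}\left(\frac dn\right)nq^{n^2/8}$ with $d=-8,-4$.
- For $\lambda=1/24$, they are multiples of $\sum_{n>0}\left(\frac dn\right)nq^{n^2/24}$ with $d=-12,-24,-36$. These characters modulo $24$ are distinct.
- For $\lambda=1/120$ and $\lambda=49/120$, the two shadows differ by $\tau\mapsto\tau+\frac12$, and each contains both $q^\lambda$ and $q^{\lambda+1}$.

The 28 shadows are therefore linearly independent, and Theorem A applies. ∎

**Corollary 2.** (1) Combine Theorem A with Mahler's theorem.

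(2) By the holomorphic anomaly equation in [BPI], $(f_2+E_2/8)/\eta$ is mock modular of weight $\frac32$, with shadow a nonzero multiple of $\eta$. So $f_2,Df_2,\dots,D^{n-1}f_2$ are algebraically independent over $K$. The derivative formula in [BPI] gives

$$Df_k\in\mathbb Q[E_2,E_4,E_6,f_2,\dots,f_{k+2}].$$

Hence those $n$ functions lie in $K[f_2,f_4,\dots,f_{2n}]$, which therefore has transcendence degree $n$ over $K$.

(3) The class number series is mock modular of weight $\frac32$ with nonzero shadow [Za]. Rogers' series is a multiple of $q^{-1/8}\widetilde{\eta^3}$. The logarithmic $D$-derivative of MacMahon's product is $G_3$. ∎

## 5. Proof of Theorem B

### Preliminaries

Let $\varphi$ be a periodic function on a lattice in $\mathbb Q^r$. Then $\sum_{x>0}\varphi(x)q^{Q(x)}$ is a linear combination of cone series.

Replacing the condition $x>0$ by $x>v$ adds an $\mathbb F$-linear combination of face series. For the Appell matrix we require $v_1=0$. To see this, move one coordinate of $v$ at a time. Finitely many slices $x_i=\text{const}$ are crossed, and on each we complete the square and use induction.

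In particular, completing the square writes $f_{a,b,c}$ and $\overline f_{a,b,c}$ in terms of cone series for $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$ and its faces. Expanding denominators does the same for $m$ and $\overline m$ with the Appell matrix. This may require rescaling $\tau$ and, for $m$, a modular prefactor.

We will track growth for use in Section 6. Let $\mathcal E$ consist of the $\rho\in\mathcal R$ such that, for some nonzero polynomial $P$ in some $q^{1/N}$, the function $P\rho$ extends holomorphically to a sector $\{|\tau|>R,\ |\arg\tau|<\alpha_0\}$ and is $O(e^{C|\tau|})$ there. It has three properties.

- **(E1)** $\mathcal E$ is a ring, stable under $T$. It contains $\mathbb F$ and the factors $(c\tau+d)^k$ of nonnegative matrices.
- **(E2)** If $\rho\in\mathcal R$ and $\gamma$ is nonnegative with $c>0$, then $\rho\circ\gamma\in\mathcal E$. Indeed, $\rho\circ\gamma$ is meromorphic at $\infty$.
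- **(E3)** An element of $\mathcal E$ with an integer period lies in $\mathbb F$. Indeed, $P\rho$ is then entire, periodic and $O(e^{C'|\operatorname{Im}\tau|})$, so it is a Laurent polynomial in a root of $q$.

We prove Theorem B with $\mathcal E$ in place of $\mathcal R$. Write $\operatorname{sig}A$ for the number of positive eigenvalues minus the number of negative ones.

**Proposition 5.1.** *For some $\alpha_0>0$ and all $\tau$ with $0<\arg\tau<\alpha_0$,*

$$\Theta_\mu(\tau)=\frac{e(\operatorname{sig}A/8)}{\sqrt{|\Lambda^*/\Lambda|}}\,\tau^{-r/2}\sum_\nu e(\langle\mu,\nu\rangle)\Theta_\nu(-1/\tau)+\sum_jh_j(\tau)\psi_j(-1/\tau).\tag{6}$$

*The last sum is finite, and each $\psi_j$ is an $\mathbb F$-linear combination of face series. Each $h_j$ is holomorphic for $|\arg\tau|<\alpha_0$ and is $O(e^{C/|\tau|})$ as $\tau\to0$.*

### Proof when all principal minors are nonzero

**Step 1: contours.** Let $S\subset\{1,\dots,r\}$ have complement $S'$, and let $\epsilon\in\{\pm1\}^{S'}$. Put

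$$\Omega=\{y\in\mathbb R^r:\epsilon_iy_i\ge0\text{ for }i\in S'\}.$$

A *field* on $\Omega$ is a Lipschitz map $\xi:\Omega\to\mathbb R^r$, positively homogeneous of degree one, such that

- $\langle\xi(y),y\rangle>0$ for $y\ne0$;
- $\xi_i(y)=0$ whenever $i\in S'$ and $y_i=0$.

One example is $\xi_i(y)=y_i^2(Ay)_i/|y|^2$. Indeed, if all $y_i(Ay)_i$ vanished for some $y\ne0$, the principal minor on the support of $y$ would be zero.

For $n,s\in\mathbb R^r$ define

$$W^A_\epsilon(n,s)=\int e(\tau Q(x)+n\cdot x)\,dx_1\wedge\dots\wedge dx_r$$

over the chain $x=s+\xi(y)+iy$, $y\in\Omega$, oriented by $y$. We have $\operatorname{Im}Q(\xi(y)+iy)=\langle\xi(y),y\rangle\gg|y|^2$. So the integrand has Gaussian decay, and $W^A_\epsilon$ is holomorphic in a sector $|\arg\tau|<\alpha_0$. We use only finitely many fields, so one $\alpha_0$ suffices.

The integral does not depend on $\xi$. Fields form a convex set, and we apply Stokes' theorem to the linear homotopy between two of them. The side boundaries lie in hyperplanes $x_i=s_i$, on which the form vanishes.

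For $S=\emptyset$ and $\epsilon=(1,\dots,1)$, written $+$, we may take $\xi(y)=y$. Rotating this chain through the angle $\pi/4$ gives, for $0<\arg\tau<\alpha_0$,

$$W^A_+(n,s)=\int_{x>s}e(\tau Q(x)+n\cdot x)\,dx.\tag{7}$$

**Step 2: Gaussian integration.** Let $A_S$ be the principal submatrix on $S$, with quadratic form $Q_S$. Put

$$A'=A_{S'}-A_{S'S}A_S^{-1}A_{SS'},\qquad n'=n_{S'}-A_{S'S}A_S^{-1}n_S.$$

The principal minors of $A'$ are quotients of those of $A$, so they are nonzero.

Replace the coordinates $x_S$ by $x_S+A_S^{-1}A_{SS'}x_{S'}$. This splits $A$ as $A_S\oplus A'$, and we may use a product field. Diagonalize $A_S$ orthogonally. For an eigenvalue $\lambda$ use the line $(\operatorname{sgn}\lambda+i)\mathbb R$, on which

$$\int e^{\pi i\tau\lambda x^2}dx=\operatorname{sgn}(\lambda)\,e(\operatorname{sgn}(\lambda)/8)\,(\tau|\lambda|)^{-1/2}.$$

With $c_S=e(\operatorname{sig}A_S/8)|\det A_S|^{-1/2}$, we obtain, for $\epsilon\in\{\pm1\}^{S'}$,

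$$W^A_\epsilon(n,s)=\operatorname{sgn}(\det A_S)\,c_S\,\tau^{-|S|/2}\,e\!\left(-Q_S(A_S^{-1}n_S)/\tau\right)W^{A'}_\epsilon(n',s_{S'}).\tag{8}$$

**Step 3: a degree identity.** Fix a small $w\in\mathbb R^r$ such that $1,w_1,\dots,w_r$ are linearly independent over $\mathbb Q$. Let $n\in N^{-1}\mathbb Z^r$. No coordinate of $A_S^{-1}(n+w)_S$ or of $(n+w)'$ vanishes.

Call $S$ *active* if $A_S^{-1}(n+w)_S<0$; the empty set is always active. Let $\epsilon(S,n)$ be the sign vector of $(n+w)'$. The vectors $n'$ lie in a fixed lattice, so for $w$ small enough

$$\epsilon_i(S,n)\,n_i'\ge0\quad\text{for all }n,\ S\text{ and }i\in S'.\tag{9}$$

For $\epsilon\in\{\pm1\}^r$, consider the piecewise linear map

$$\Phi(t)=\sum_{t_i\ge0}t_i\epsilon_i\mathbf e_i+\sum_{t_i<0}t_iA\mathbf e_i,$$

where the $\mathbf e_i$ are the standard basis vectors. Suppose $\Phi(t)=0$ and let $S=\{i:t_i<0\}$. Then $A_St_S=0$. Positivity of $Q$ on the orthant forces $S=\emptyset$, and then $t=0$.

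The same holds along the linear homotopy from $A$ to the identity matrix. So $\Phi$ is proper and has the same degree as for the identity matrix. That degree is $1$ if $\epsilon=+$ and $0$ otherwise.

Now count the preimages of $n+w$. The orthant with negative coordinates $S$ contains one exactly when $S$ is active and $\epsilon(S,n)=\epsilon_{S'}$. The Jacobian there is $\det A_S\prod_{i\in S'}\epsilon_i$. Thus

$$\sum_{\substack{S\text{ active}\\ \epsilon(S,n)=\epsilon_{S'}}}\operatorname{sgn}(\det A_S)\prod_{i\in S'}\epsilon_i=\begin{cases}1&\epsilon=+,\\0&\text{otherwise.}\end{cases}$$

Multiply by $W^A_\epsilon(n,s)$ and sum over $\epsilon\in\{\pm1\}^r$. For fixed $S$, the sum over $\epsilon_S$ joins the orthants into the cone $\Omega$ of Step 1. By (8),

$$W^A_+(n,s)=\sum_{S\text{ active}}c_S\,\tau^{-|S|/2}\,e\!\left(-Q_S(A_S^{-1}n_S)/\tau\right)\Big(\prod_{i\in S'}\epsilon_i(S,n)\Big)W^{A'}_{\epsilon(S,n)}(n',s_{S'}).\tag{10}$$

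**Step 4: Poisson summation.** Let $\beta(s)$ be a smooth bump function of integral $1$. Support it on vectors $s>0$ so small that $x>s$ is equivalent to $x>0$ for $x\in\Lambda^*$. The function $e(\tau Q(x))\int_{s<x}\beta(s)\,ds$ is a Schwartz function. Poisson summation and (7) give

$$\Theta_\mu(\tau)=N^{-r}\sum_{n\in N^{-1}\mathbb Z^r}e(-n\cdot\mu)\int\beta(s)W^A_+(n,s)\,ds.$$

Insert (10). In the integral defining $W^{A'}_{\epsilon(S,n)}$ we have

$$e(n'\cdot x)=e(n'\cdot s_{S'})\,e(n'\cdot(\xi(y)+iy)).$$

The second factor is independent of $s$, and it has modulus at most $1$ by (9). Integration by parts in $s$ gives, for every $M$,

$$\Big|\int\beta(s)W^{A'}_{\epsilon(S,n)}(n',s_{S'})\,ds\Big|\le C_M(\tau)(1+|n'|)^{-M}.$$

Here $C_M$ is locally bounded in the sector and is $O(|\tau|^{-r/2})$ as $\tau\to0$.

So, apart from the factor $e(-Q_S(A_S^{-1}n_S)/\tau)$, the sum over $n_{S'}$ is holomorphic in the whole sector, with polynomial growth at $0$. It is periodic in $n_S$. Indeed, shifting $(n_S,n_{S'})$ by $(l,A_{S'S}A_S^{-1}l)$, with $l$ a sufficiently divisible integer vector, changes neither $n'$ nor $e(-n\cdot\mu)$.

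Put $x=-A_S^{-1}n_S$. Then $S$ is active exactly when $x>A_S^{-1}w_S$. The remaining sum is therefore a sum of $e(-Q_S(x)/\tau)$ over a shifted orthant, with periodic coefficients. All the sums converge absolutely.

The proper subsets $S$ contribute to the last sum in (6). For $S=\{1,\dots,r\}$, the vector $x$ runs over $\Lambda^*$, and

$$e(-n\cdot\mu)=e(\langle\mu,x\rangle),\qquad N^{2r}|\det A|=|\Lambda^*/\Lambda|.$$

Moving the vertex of the orthant to $0$ gives the main term of (6). ∎

### Proof for the Appell matrix

For $a,b\in N^{-1}\mathbb Z^2$ put

$$\Theta[a,b](\tau)=\sum_{x\in a+\mathbb Z^2,\ x>0}e(\tau Q(x)+\langle x,b\rangle).$$

The corresponding coefficient functions span the functions on $\Lambda^*/\Lambda$. In these terms, the main term required in (6) is $\tau^{-1}e(\langle a,b\rangle)\Theta[-b,a](-1/\tau)$.

We may assume $0<a_2\le1$. Put $v=a_2\tau+b_1+b_2$ and

$$\Psi(x)=\frac{e(\tau x^2/2+vx)}{1-e(\tau x+b_1)}.$$

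Summing over $x_2$ gives $\Theta[a,b]=e(a_2b_1)P$, where $P=\sum_{x\in a_1+\mathbb Z,\,x>0}\Psi(x)$.

For $|\arg\tau|<\pi/8$ and small $s>0$, let $\ell=s+e^{\pi i/4}\mathbb R$, oriented upwards. Define

$$h(\tau)=\int_\ell\Psi(x)\,dx,\qquad I(\tau)=\int_\ell\frac{\Psi(x)\,dx}{1-e(x-a_1)}.$$

Both are independent of small $s$ and holomorphic in the sector. As $\tau\to0$ we may keep $s$ fixed, and then $|1-e(\tau x+b_1)|\gg|\tau|$ on $\ell$. So both are $O(e^{C/|\tau|})$.

Let $0<2\varepsilon<\arg\tau$. By the residue theorem, $P$ is the integral of the integrand of $I$ along the path from $e^{-i\varepsilon}\infty$ to $s$ to $e^{\pi i/4}\infty$. So $P-I$ is an integral along a path that can be pushed into the lower half-plane. Expanding the denominator there gives

$$P-I=\sum_{n\ge1}e(na_1)\int_\ell\Psi(x)e(-nx)\,dx.$$

Move the $n$-th line to $\ell+n/\tau$. This crosses the poles $y/\tau$ with $y\in\mathbb Z-b_1$ and $0<y\le n$. We obtain

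$$P=I+h\sum_{n\ge1}e\Big(na_1+\frac{vn-n^2/2}\tau\Big)+\frac1\tau\sum_{\substack{y\in\mathbb Z-b_1\\y>0}}\ \sum_{\substack{n\in\mathbb Z\\n\ge y}}e\Big(na_1+\frac{y^2/2+vy-ny}\tau\Big).$$

After completing the square, the first sum is an $\mathbb F$-linear combination of face series evaluated at $-1/\tau$. In the double sum, put $x=(y,\ n-y-b_1-b_2)\in-b+\mathbb Z^2$. After multiplication by $e(a_2b_1)$, the summand becomes

$$e(\langle a,b\rangle)\,e(-Q(x)/\tau+\langle x,a\rangle).$$

Moving the lower bound for $x_2$ to $0$ gives (6). ∎

### Deduction of Theorem B

Replace $\tau$ by $1/\bar\tau$ in (6) and take complex conjugates. Cone series have real coefficients, and $\overline{h_j(1/\bar\tau)}\in\mathcal E$. So, modulo $\mathcal E$-linear combinations of face series,

$$\tau^{-r/2}\Theta_\mu(-1/\tau)\equiv\frac{e(-\operatorname{sig}A/8)}{\sqrt{|\Lambda^*/\Lambda|}}\sum_\nu e(-\langle\mu,\nu\rangle)\Theta_\nu(\tau).$$

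Also $\Theta_\mu(\tau+1)=e(Q(\mu))\Theta_\mu(\tau)$. These two matrices define the Weil representation $\omega$ of the metaplectic group, which has finite image [Br, §1.1].

Since $L\tau=1-1/(\tau+1)$, Theorem B holds for $T$ and $L$. By induction on $r$, the face series that occur lie in a finite set of face series whose $\mathcal E$-span is stable under $T$ and $L$. The theorem follows for all words in $T$ and $L$. ∎

## 6. Proof of Theorem C

Clearly (1) implies (2). Also (3) implies (1), since quasimodular forms are algebraic over $\mathbb C(E_2,E_4,E_6)$. We prove that (2) implies (3).

A *tower* is a finite family of elements $g_j\in\mathcal G$, each with an integer period and a weight $k_j\in\frac12\mathbb Z$, such that

$$g_j|_{k_j}\gamma-g_j\in\sum_{k_l<k_j}\mathcal E\,g_l\qquad(\gamma\in\Gamma^+).$$

By Section 5, every cone series belongs to a tower, with weight half its rank. It suffices to shrink $\Gamma$ until all the Weil representations involved are trivial on the lifts $(\gamma,J_\gamma)$. Each monomial $aZ^j$ with $a$ modular also belongs to a tower.

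Unions and products of towers are towers. So is the rescaling of a tower by $t\in\mathbb Q_{>0}$, for a smaller $\Gamma$. This is because diagonal conjugation preserves nonnegativity and $\eta(t\tau)/\eta(\tau)$ is a modular function. Hence $F$ lies in the $\mathbb F$-span of a tower.

Let $\mathcal D$ be the set of elements of $\mathcal G$ that satisfy an algebraic differential equation over $K$. It is a $\Gamma^+$-stable $\mathcal R$-algebra. Let $\mathcal A_{\le k}$ be the $\mathcal R$-span of the monomials $aZ^j$ of weight at most $k$.

**Step 1.** *Let $f\in\mathcal D$. Suppose that all the $f|_k\gamma-f$, $\gamma\in\Gamma^+$, lie in the $\mathcal R$-span of finitely many fixed monomials $aZ^j$ of weight less than $k$. Then $f\in\mathcal A_{\le k}$.*

If no monomials occur, this is Lemma 2.1(a). Otherwise we use induction on the largest exponent $s$ of $Z$. Write

$$f|_k\gamma-f\equiv\sum_\alpha r_{\alpha,\gamma}a_\alpha Z^s\pmod{\mathcal Z_s},$$

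with linearly independent homogeneous $a_\alpha\in\mathbf M$. Give $r_\alpha$ the weight $\kappa_\alpha=k-w(a_\alpha)-2s>0$.

Choose a maximal subfamily $\{r_\nu\}$ that is independent together with $u$. Every other $r_\alpha$ has the form

$$r_{\alpha,\gamma}=\sum_{\kappa_\nu=\kappa_\alpha}c_{\alpha\nu}r_{\nu,\gamma}+c_\alpha u_\gamma+\rho_\alpha|_{\kappa_\alpha}\gamma-\rho_\alpha,$$

where $c_\alpha=0$ unless $\kappa_\alpha=2$. Summing over these $\alpha$, subtract from $f$ the element

$$\sum_\alpha a_\alpha\Big(\rho_\alpha Z^s+\frac{c_\alpha}{s+1}Z^{s+1}\Big)\in\mathcal A_{\le k}.$$

The hypotheses still hold. Now $f|_k\gamma-f\equiv\sum_\nu r_{\nu,\gamma}b_\nu Z^s\pmod{\mathcal Z_s}$, where $b_\nu=a_\nu+\sum_\alpha c_{\alpha\nu}a_\alpha\ne0$.

If the subfamily were nonempty, Proposition 2.2 would give $f\notin\mathcal D$. So it is empty, and we have lowered $s$.

**Step 2.** *Let $V_{\le k}$ be the $\mathcal R$-span of the members of a tower that have weight at most $k$. Then $V_{\le k}\cap\mathcal D\subset\mathcal A_{\le k}$.*

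We use induction on $k$. Let $g_1,\dots,g_n$ be the members of weight $k$, and let $V_{<k}$ be the span of those of lower weight. The vectors $(\rho_j)\in\mathcal R^n$ with $\sum\rho_jg_j\in\mathcal D+V_{<k}$ form a $\Gamma^+$-stable subspace.

By Lemma 2.1(c) and the induction hypothesis, it suffices to treat $f=\sum c_jg_j+v\in\mathcal D$, with $c_j\in\mathbb C$ and $v\in V_{<k}$. For such $f$, all the $f|_k\gamma-f$ lie in the finite-dimensional $\mathcal R$-space $V_{<k}\cap\mathcal D$. By the induction hypothesis, Step 1 applies.

**Step 3.** *The $\mathcal R$-linear relations among the members of a tower are generated by the $\mathbb F$-linear ones.*

Order the members by weight, and discard each one that lies in the $\mathbb F$-span of its predecessors. What remains is a tower that is linearly independent over $\mathbb F$. We must show that it is linearly independent over $\mathcal R$.

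If not, let $k$ be least such that the members of weight at most $k$ are dependent. The weight $k$ parts of their relations form a nonzero $\Gamma^+$-stable subspace. By Lemma 2.1(c), there is a relation

$$\sum_{k_j=k}c_jg_j=\sum_{k_l<k}\rho_lg_l$$

with constants $c_j$ not all zero. The $g_l$ on the right are independent over $\mathcal R$, so the $\rho_l$ are periodic.

Apply $|_k\gamma$ for some $\gamma\in\Gamma^+$ with $c>0$. The left side changes by an element of $\sum_{k_l<k}\mathcal Eg_l$. By (E2), the right side becomes an element of that same module. Comparing coefficients gives $\rho_l\in\mathcal E$. By (E3), $\rho_l\in\mathbb F$, which contradicts independence over $\mathbb F$.

**Conclusion.** Suppose $F\in\mathcal D$. By Step 2, $F$ is an $\mathcal R$-linear combination of finitely many monomials $aZ^j$. Apply Step 3 to a tower that contains these monomials and has $F$ in its $\mathbb F$-span. It shows that the coefficients can be taken in $\mathbb F$. ∎
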